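# Quasi-Polynomial Algorithms for Agnostically Learning $\mathsf{AC}^0[p]$ via Rank Relaxations

Claude

*Autonomous unpublished manuscript*

## Abstract

Suppose that we may query an arbitrary Boolean function $f$ on $n$ bits. Fix a prime $p$, and let $\mathrm{opt}$ be the error of the best approximation to $f$ by a polynomial-size constant-depth circuit with AND, OR, NOT and $\mathrm{MOD}_p$ gates. An agnostic learner must find a hypothesis whose error is close to $\mathrm{opt}$.

The best known quasi-polynomial time learner, due to Carmosino, Impagliazzo, Kabanets and Kolokolova, has error $\mathrm{polylog}(n)\cdot\mathrm{opt}$. They left open whether error $\mathrm{opt}+\varepsilon$ can be reached. We give a learner with this error whose running time is quasi-polynomial for every $\varepsilon\ge 1/\mathrm{polylog}(n)$. For smaller $\varepsilon$, we obtain error $(1+\gamma)\,\mathrm{opt}+\varepsilon$ in time quasi-polynomial in $n/\varepsilon$, for every $\gamma\ge1/\mathrm{polylog}(n)$. Both results hold under any product distribution, and both extend to all polynomials of polylogarithmic degree over $\mathbb F_p$.

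We follow an idea of Dwork, Nikolov and Talwar: an intractable class may be replaced by any efficient relaxation of small mean width. Our relaxation is a matrix rank taken from Smolensky's lower bound. We control its mean width using the fact that Reed–Muller codes achieve capacity on the erasure channel.

## 1 Introduction

Data is seldom described exactly by the models that a learner has in mind. The agnostic model [16] therefore assumes nothing about the target function, and compares the learner with the best member of a fixed class. Here the class is $\mathsf{AC}^0[p]$: constant-depth circuits with AND, OR, NOT and $\mathrm{MOD}_p$ gates of unbounded fan-in, for a prime $p$.

The target is an arbitrary function $f:\{0,1\}^n\to\{0,1\}$. The learner can evaluate $f$ at points of its choice, and can draw samples from a product distribution $\mu$, such as the uniform distribution. The error of a hypothesis $h$ is $\mathrm{err}(h)=\Pr_{x\sim\mu}[h(x)\ne f(x)]$. We write $\mathrm{opt}$ for the least error of an $\mathsf{AC}^0[p]$ circuit of size $s$ and depth $\Delta$. The hypothesis may be any Boolean circuit.

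Without modular gates, the problem is well understood for the uniform distribution. Such circuits are approximated by real polynomials of low degree [19], and polynomial regression gives error $\mathrm{opt}+\varepsilon$ in quasi-polynomial time [13]. A single parity gate defeats this method. Even for $\mathrm{opt}=0$, no quasi-polynomial learner was known until Carmosino, Impagliazzo, Kabanets and Kolokolova [2] derived one from natural proofs.

The same authors later gave an agnostic learner with error $\mathrm{polylog}(n)\cdot\mathrm{opt}$ under the uniform distribution [3]. This guarantee is vacuous when, say, one percent of the values of $f$ are corrupted. Even with an ideal natural proof, their method gives only $O(\mathrm{opt})$, and they asked for a learner with error $\mathrm{opt}+\varepsilon$. Our first result provides one.

**Theorem 1.1.** *Fix a prime $p$ and a depth $\Delta$. There is an algorithm that, for every $f$ and every product distribution $\mu$, outputs with probability at least $9/10$ a circuit $h$ with*
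$$\mathrm{err}(h)\le \mathrm{opt}+\varepsilon .$$
*Its running time is $\exp\big(O(\varepsilon^{-2}\log^2 n\,\log^{2\Delta}(s/\varepsilon))\big)$.*

For polynomial size, this is quasi-polynomial whenever $\varepsilon\ge1/\mathrm{polylog}(n)$. It is not quasi-polynomial for $\varepsilon=1/\mathrm{poly}(n)$. Our second result reaches such accuracy at the cost of a factor arbitrarily close to one.

**Theorem 1.2.** *In the same setting, there is an algorithm that outputs with probability at least $9/10$ a circuit $h$ with*
$$\mathrm{err}(h)\le(1+\gamma)\,\mathrm{opt}+\varepsilon .$$
*Its running time is $\exp\big(O(\gamma^{-6}\log^2(n/\varepsilon)\log^{2\Delta}(s/\varepsilon))\big)$.*

Thus the polylogarithmic factor in [3] drops to $1+\gamma$, also when $\mathrm{opt}$ is very small. Both theorems follow from results for polynomials over $\mathbb F_p$. In particular, we compete with the best polynomial of degree $d$, up to additive error $\varepsilon$, in time $\exp(O(d^2\varepsilon^{-2}\log^2n))$.

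### 1.1 Techniques

Our starting point is the work of Dwork, Nikolov and Talwar [5] on private release of marginals. They denoise a vector by projecting it onto a tractable superset of an intractable polytope. Their analysis does not need the superset to approximate the polytope in every direction. It needs only a small mean width, that is, a good approximation in a *random* direction.

For us the intractable set is a Reed–Muller code. We relax the distance to the code by an efficiently computable lower bound $\phi$. The mean width of $\phi$ measures how far it falls below half the block length on a random string. Our relaxation does not come from a convex program, so we use a prediction rule of Cover [4] in place of projection. The expected number of mistakes of this rule is at most the distance to the code plus the mean width. The distance appears with coefficient exactly one.

The relaxation is built from the dimension count of Smolensky [26, 27], which Razborov and Rudich [24] used as a natural property. We need this count to certify relative distance almost $1/2$ on a random string. That reduces to showing that a random half of the coordinates of a rate-$1/2$ Reed–Muller code has almost full rank, which follows by the method of Kudekar et al. [18].

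Cover's rule works on a complete truth table. To obtain a concise hypothesis for $f$, we apply it to a short table produced by a Nisan–Wigderson design [20], as in [2]. We need no hardness amplification, which is the step that multiplies the noise in [3].

For Theorem 1.2 we add up several copies of $f$ modulo $p$, so that a tiny error rate becomes a moderate one. We learn the sum by the additive algorithm, and decode it with a loss of only $1+\gamma$.

### 1.2 Related Work

The closest work is [3]. To our knowledge, its bound was the best available for this problem. See [9] for a recent survey of learning from natural proofs, and [15] for agnostic query learners with nontrivial savings for other classes. Queries are believed to be necessary: for $p=2$, the problem with only random examples contains learning parity with noise.

For polynomials over $\mathbb F_2$, the case $d=1$ is the Goldreich–Levin algorithm [10]. Tulsiani and Wolf [28] find a correlating quadratic. Gopalan, Klivans and Zuckerman [11] list-decode degree $d$ up to radius $2^{-d}$. These algorithms output polynomials, while ours outputs a general circuit, but they do not handle constant error rates at growing degree. Saptharishi, Shpilka and Volk [25] use erasure properties of Reed–Muller codes to correct *random* errors. Our errors are adversarial.

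The random-playout implementation of Cover's rule appears in [1, 21], and Rakhlin and Sridharan [22] combine this approach with semidefinite relaxations. Kothari and Livni [17] turn refutation algorithms into agnostic learners by a different route, using a hybrid argument and agnostic boosting [6, 14]. Decoding a sum of copies by voting is familiar from XOR and direct product theorems [8, 12]. Our contributions are the relaxation with tolerance close to $1/2$, its use for learning without loss in $\mathrm{opt}$, and the nearly lossless decoding step.

## 2 Preliminaries

### 2.1 Notation

The prime $p$ and the depth $\Delta$ are fixed, and constants in $O(\cdot)$ may depend on them. We write $\mathbb F=\mathbb F_p$ and regard bits as the elements $0,1\in\mathbb F$. Throughout, $n\ge2$, $d\ge1$ and $\varepsilon,\gamma\in(0,1/2]$. Hamming distance, unnormalized, is denoted by $\mathrm{dist}$, and $(a)_+=\max\{a,0\}$.

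Given $\ell$, let $N=p^\ell$, and let $V_k$ be the space of functions $\mathbb F^\ell\to\mathbb F$ of degree at most $k$. We use three standard facts.

- The monomials of total degree at most $k$ and individual degrees below $p$ form a basis of $V_k$.
- Composition with an affine map does not increase degree.
- Every function $\mathbb F^r\to\mathbb F$ has degree at most $(p-1)r$.

### 2.2 Agnostic Learning

Let $\mu=\mu_1\times\dots\times\mu_n$. The learner need not know $\mu$, since it can sample from $\mu_j$ by reading one coordinate of a fresh sample. A hypothesis is a deterministic circuit with no access to $f$. The *expected error* of a learner is the expectation of $\mathrm{err}(h)$ over its samples and coins. It suffices to bound this expectation.

**Lemma 2.1.** *Suppose that we have $K$ learners, each running in time $T$, and that one of them has expected error at most $\theta$. Then in time $\mathrm{poly}(n,K,T,1/\varepsilon)$ we can find, with probability at least $9/10$, a hypothesis of error at most $\theta+\varepsilon$.*

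*Proof.* We may assume $\theta\le1$. By Markov's inequality, one run of the good learner has error at most $\theta+\varepsilon/2$ with probability at least $\varepsilon/3$. Run each learner $\lceil9/\varepsilon\rceil$ times. Some run achieves this error, except with probability $e^{-3}<1/20$. Using fresh samples and queries, estimate all the errors to within $\varepsilon/4$, with total failure probability at most $1/20$. Output the hypothesis with the smallest estimate. ∎

### 2.3 Circuits and Polynomials

Define
$$\mathrm{opt}_d(f)=\min_P\ \Pr_{x\sim\mu}[P(x)\ne f(x)],$$
where $P$ ranges over polynomials over $\mathbb F$ of degree at most $d$. These polynomials need not be Boolean valued.

**Lemma 2.2 ([23, 26]).** *Let $c$ be an $\mathsf{AC}^0[p]$ circuit of size $s$ and depth $\Delta$. For every distribution $\mu$, there is a polynomial $P$ over $\mathbb F$ of degree at most $((p-1)\lceil\log_2(s/\varepsilon)\rceil)^\Delta$ with $\Pr_{x\sim\mu}[P(x)\ne c(x)]\le\varepsilon$.*

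Hence $\mathrm{opt}_d(f)\le\mathrm{opt}+\varepsilon$ for some $d=O(\log^\Delta(s/\varepsilon))$. From now on we work with polynomials.

### 2.4 Sharp Thresholds

For a family $\mathcal A$ of subsets of a finite set, let $\Pr_q[\mathcal A]$ be the probability that $\mathcal A$ contains a random subset including each element independently with probability $q$.

**Theorem 2.3 (Friedgut and Kalai [7]).** *There is an absolute constant $c_0$ with the following property. Let $\mathcal A$ be an increasing family of subsets of an $M$-element set, invariant under a transitive permutation group. Let $0<\eta<1/2$ and $\delta=c_0\log(1/(2\eta))/\log M$. If $\Pr_q[\mathcal A]>\eta$ and $q+\delta\le1$, then $\Pr_{q+\delta}[\mathcal A]>1-\eta$.*

## 3 The Playout Algorithm and Relaxations

This section reduces agnostic learning to the design of a relaxation. We first recall how a relaxation predicts the bits of a string, and then turn the predictor into a hypothesis.

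### 3.1 Cover's Rule

**Definition 3.1.** An *efficient relaxation* of a set $\mathcal C\subseteq\mathbb F^N$ is a function $\phi:\{0,1\}^N\to\mathbb Z$, computable in time $\mathrm{poly}(N)$, such that

1. changing one bit of $y$ changes $\phi(y)$ by at most $1$;
2. $\phi(y)\le\mathrm{dist}(y,Q)$ for all $y\in\{0,1\}^N$ and $Q\in\mathcal C$.

Its *mean width* is $w(\phi)=N/2-\mathbb E\,\phi(\sigma)$, where $\sigma$ is uniform in $\{0,1\}^N$.

To explain the name, write bits as signs and suppose that $\mathcal C$ is Boolean. Then $N-2\phi(y)$ is an upper bound on $\max_{Q\in\mathcal C}\langle y,Q\rangle$, the width of $\mathcal C$ in direction $y$. The average of this upper bound is $2w(\phi)$.

> **Algorithm 3.1: Playout$_\phi$**
>
> **Input:** an index $i\in[N]$ and bits $y_1,\dots,y_{i-1}$.
>
> 1. Draw uniform bits $\sigma_{i+1},\dots,\sigma_N$.
> 2. Let $g=\phi(y_{<i},0,\sigma_{>i})-\phi(y_{<i},1,\sigma_{>i})$.
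> 3. **Output** $1$ if $g=1$, $0$ if $g=-1$, and a fair coin if $g=0$.

**Lemma 3.2 ([4]).** *For every $y\in\{0,1\}^N$, the expected number of indices $i$ at which Playout$_\phi$, given $y_{<i}$, fails to output $y_i$ equals $\phi(y)+w(\phi)$.*

*Proof.* Let $\Phi_i=\mathbb E\,\phi(y_{\le i},\sigma_{>i})$, and let $G_b=\mathbb E\,\phi(y_{<i},b,\sigma_{>i})$. Then $\Phi_i=G_{y_i}$ and $\Phi_{i-1}=(G_0+G_1)/2$. Since $g\in\{-1,0,1\}$, the algorithm outputs $1$ with probability $(1+G_0-G_1)/2$. Its probability of a mistake at $i$ is therefore
$$\frac12+\frac{G_{y_i}-G_{1-y_i}}2=\frac12+\Phi_i-\Phi_{i-1}.$$
The sum over $i$ is $N/2+\phi(y)-\mathbb E\,\phi(\sigma)$. ∎

### 3.2 Learning with a Relaxation

Let $r=\lceil\log_pn\rceil$, let $\mathbb K$ be the field with $p^r$ elements, and fix distinct $\alpha_1,\dots,\alpha_n\in\mathbb K$. Let $\ell=rm$ for a positive integer $m$. Identify $\mathbb F^\ell$, linearly over $\mathbb F$, with the univariate polynomials over $\mathbb K$ of degree less than $m$. List these as $a_1,\dots,a_N$, so that functions on $\mathbb F^\ell$ are strings of length $N$.

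A *seed* is an array $z$ of independent bits $z_{j,u}\sim\mu_j$, for $j\in[n]$ and $u\in\mathbb K$. It defines the points and labels
$$x^z(a)=\big(z_{1,a(\alpha_1)},\dots,z_{n,a(\alpha_n)}\big),\qquad y^z_i=f(x^z(a_i)).$$
For each fixed $a$, the point $x^z(a)$ has distribution $\mu$. Set $D=(p-1)rd$.

**Lemma 3.3.** $\mathbb E_z\min_{Q\in V_D}\mathrm{dist}(y^z,Q)\le N\cdot\mathrm{opt}_d(f)$.

*Proof.* Fix $z$. The map $a\mapsto a(\alpha_j)$ is $\mathbb F$-linear with values in $\mathbb K\cong\mathbb F^r$. So the $j$-th coordinate of $x^z(a)$ has degree at most $(p-1)r$ as a function of $a$. If $P$ attains $\mathrm{opt}_d(f)$, then $Q(a)=P(x^z(a))$ lies in $V_D$. For each $i$, the probability over $z$ that $Q(a_i)\neq y^z_i$ is $\mathrm{opt}_d(f)$. ∎

Given $i$ and $x\in\{0,1\}^n$, let $z[i,x]$ be the seed obtained from $z$ by writing $x_j$ in position $(j,a_i(\alpha_j))$, for every $j$. For $i'\ne i$, the polynomials $a_i$ and $a_{i'}$ agree at fewer than $m$ of the points $\alpha_j$. Hence the label $y^{z[i,x]}_{i'}$ depends on fewer than $m$ known coordinates of $x$.

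> **Algorithm 3.2: RelaxedLearn$_\phi$**
>
> **Input:** queries to $f$; samples from $\mu$; an efficient relaxation $\phi$ of $V_D$.
>
> 1. Draw a seed $z$, a uniform index $i\in[N]$, and the coins for one run of Playout$_\phi$.
> 2. For each $i'<i$, tabulate the function $x\mapsto y_{i'}^{z[i,x]}$ using at most $2^{m-1}$ queries.
> 3. **Output** the circuit $h$ that, on input $x$, looks up these $i-1$ labels and runs Playout$_\phi$ on them with the stored coins.

**Theorem 3.4.** *RelaxedLearn$_\phi$*

1. *makes at most $N^2$ queries;*
2. *runs in time $\mathrm{poly}(n,N)$;*
3. *has expected error at most $\mathrm{opt}_d(f)+w(\phi)/N$.*

*Proof.* The first two claims hold because $2^m\le N$, a seed has at most $pn^2$ bits, and $\phi$ is efficiently computable.

For the third, draw $x\sim\mu$ independently of the algorithm, and put $z'=z[i,x]$. Conditioned on $i$ and the stored coins, $z'$ is distributed as a seed. Thus $z'$, $i$ and the coins are independent. We have $f(x)=y_i^{z'}$, and $h(x)$ is the prediction of Playout$_\phi$ from $y^{z'}_{<i}$. By Lemma 3.2,
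$$\Pr[h(x)\ne f(x)]=\frac{\mathbb E\,\phi(y^{z'})+w(\phi)}N .$$
Definition 3.1 and Lemma 3.3 give $\mathbb E\,\phi(y^{z'})\le N\cdot\mathrm{opt}_d(f)$. ∎

It remains to construct a relaxation of $V_D$ with mean width at most $\varepsilon N$.

## 4 Efficient Relaxation for Polynomials via Smolensky's Rank Bound

Let $\ell\ge3$ and $k=\lfloor(p-1)\ell/2\rfloor$. For $Z\subseteq\mathbb F^\ell$, let $\mathrm{rk}(Z)$ be the dimension of the restriction of $V_k$ to $Z$. Equivalently, it is the rank of the evaluation functionals on $V_k$ at the points of $Z$. Adding a point to $Z$ increases the rank by $0$ or $1$. For $y:\mathbb F^\ell\to\{0,1\}$, define
$$\phi(y)=\mathrm{rk}\big(y^{-1}(0)\big)+\mathrm{rk}\big(y^{-1}(1)\big)-\dim V_{k+D}.$$

**Lemma 4.1.** *The function $\phi$ is an efficient relaxation of $V_D$.*

*Proof.* Gaussian elimination computes $\phi$ in time $\mathrm{poly}(N)$. Changing one bit of $y$ moves a point from one preimage to the other. One rank falls by $0$ or $1$, and the other rises by $0$ or $1$. So $\phi$ changes by at most $1$.

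Now let $Q\in V_D$. For $b\in\{0,1\}$, let $A_b=\{a: y(a)=Q(a)=b\}$. Exactly $\mathrm{dist}(y,Q)$ points lie outside $A_0\cup A_1$, so
$$\mathrm{rk}(y^{-1}(0))+\mathrm{rk}(y^{-1}(1))\le\mathrm{rk}(A_0)+\mathrm{rk}(A_1)+\mathrm{dist}(y,Q).$$
For any $u_0,u_1\in V_k$, the function $(1-Q)u_0+Qu_1$ belongs to $V_{k+D}$. It equals $u_0$ on $A_0$ and $u_1$ on $A_1$. The restriction of $V_{k+D}$ to $A_0\cup A_1$ therefore contains the direct sum of the restrictions of $V_k$ to $A_0$ and to $A_1$. It follows that $\mathrm{rk}(A_0)+\mathrm{rk}(A_1)\le\dim V_{k+D}$, and hence $\phi(y)\le\mathrm{dist}(y,Q)$. ∎

To bound the mean width we estimate the terms of $\phi$ separately.

**Lemma 4.2.** *We have $\dim V_k\ge N/2$ and $\dim V_{k+D}\le N/2+O\big((D+1)N/\sqrt\ell\big)$.*

*Proof.* Let $S$ be a sum of $\ell$ independent uniform elements of $\{0,\dots,p-1\}$. Counting monomials gives $\dim V_j=N\Pr[S\le j]$. Since $S$ is symmetric about $(p-1)\ell/2$, we have $\Pr[S\le k]\ge1/2\ge\Pr[S\le k-1]$. By the local central limit theorem, $S$ takes each of the values $k,\dots,k+D$ with probability $O(1/\sqrt\ell)$. ∎

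The next lemma is a quantitative form of the capacity theorem of Kudekar et al. [18]. We give the proof, which follows theirs.

**Lemma 4.3.** *If $Z$ is a uniformly random subset of $\mathbb F^\ell$, then $\mathbb E\,\mathrm{rk}(Z)\ge N/2-O(N\log\ell/\ell)$.*

*Proof.* Let $Z_q$ contain each point independently with probability $q$. Let $\mathcal A$ be the family of sets $Y\subseteq\mathbb F^\ell\setminus\{0\}$ with $\mathrm{rk}(Y\cup\{0\})=\mathrm{rk}(Y)$. This condition says that evaluation at $0$ is spanned by the evaluations at $Y$, so $\mathcal A$ is increasing. It is invariant under $\mathrm{GL}_\ell(\mathbb F)$, which preserves $V_k$ and acts transitively on the $N-1$ nonzero points. Put $\psi(q)=1-\Pr_q[\mathcal A]$, a nonincreasing function.

Translations also preserve $V_k$. Therefore
$$\frac{d}{dq}\,\mathbb E\,\mathrm{rk}(Z_q)=\sum_{a\in\mathbb F^\ell}\mathbb E\big[\mathrm{rk}(Z_q\cup\{a\})-\mathrm{rk}(Z_q\setminus\{a\})\big]=N\psi(q).$$
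Integrating, and using Lemma 4.2, we obtain
$$\mathbb E\,\mathrm{rk}(Z)=N\int_0^{1/2}\psi(q)\,dq,\qquad\int_0^1\psi(q)\,dq=\frac{\dim V_k}N\ge\frac12 .$$

Take $\eta=1/\ell$ and $M=N-1$ in Theorem 2.3, so that $\delta=O(\log\ell/\ell)$. We claim that $\int_0^{1/2}\psi\ge1/2-\delta-\eta$. This is trivial if $\delta\ge1/2$. Otherwise there are two cases.

- If $\psi(1/2-\delta)\ge1-\eta$, then $\int_0^{1/2}\psi\ge(1/2-\delta)(1-\eta)$ by monotonicity.
- If $\psi(1/2-\delta)<1-\eta$, then Theorem 2.3 gives $\psi(1/2)<\eta$. Thus $\int_{1/2}^1\psi\le\eta$, and $\int_0^{1/2}\psi\ge1/2-\eta$.

The claim holds in both cases. ∎

For uniform $\sigma$, each of $\sigma^{-1}(0)$ and $\sigma^{-1}(1)$ is a uniformly random subset. Lemmas 4.2 and 4.3 therefore give a constant $C=C(p)$ such that
$$w(\phi)=\frac N2+\dim V_{k+D}-2\,\mathbb E\,\mathrm{rk}(Z)\le\frac{C(D+1)}{\sqrt\ell}\,N. \tag{1}$$
By McDiarmid's inequality, $\phi(\sigma)\ge N/2-w(\phi)-\sqrt N$ with probability at least $1-e^{-2}$. So $\phi$ also yields a natural property against degree $D$ on $\mathbb F^\ell$, with tolerance $1/2-O((D+1)/\sqrt\ell)$.

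We can now prove our main result for polynomials.

**Theorem 4.4.** *For every $f$ and every product distribution, there is a learner, given only $n$, $d$ and $\varepsilon$, with expected error at most $\mathrm{opt}_d(f)+\varepsilon$ and running time $\exp(O(d^2\varepsilon^{-2}\log^2n))$. Within the same asymptotic time bound, this error can be achieved with probability at least $9/10$.*

*Proof.* Let $\ell$ be the least multiple of $r$ that is at least $\max\{3,(C(D+1)/\varepsilon)^2\}$. Since $D=O(d\log n)$, we have $\ell=O(d^2\varepsilon^{-2}\log^2n)$. Run RelaxedLearn$_\phi$. Lemma 4.1, inequality (1) and Theorem 3.4 give the first statement. For the second, use accuracy $\varepsilon/2$ and apply Lemma 2.1. ∎

*Proof of Theorem 1.1.* By Lemma 2.2, choose $d=O(\log^\Delta(s/\varepsilon))$ with $\mathrm{opt}_d(f)\le\mathrm{opt}+\varepsilon/2$. Apply Theorem 4.4 with accuracy $\varepsilon/2$. ∎

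The resulting prediction rule is simple to state. Label the unseen points at random. Predict $b$ if the value of every degree-$k$ polynomial at the current point is determined by its values on the other points labeled $b$, and the same is not true for $1-b$. Otherwise toss a coin.

## 5 Relative Error and Sums of Copies

The time in Theorem 4.4 is exponential in $1/\varepsilon^2$, but only quasi-polynomial in the number of variables. When $\mathrm{opt}_d(f)$ is small, we can trade the first parameter for the second. Throughout this section,
$$\tau=\gamma/10,\qquad\xi=\tau^3/(4p).$$

### 5.1 Learning a Sum

For $t\ge1$, $\mathbf x=(x^1,\dots,x^t)$ and $b\in\mathbb F$, define
$$F_b(\mathbf x)=\mathbf 1\big[f(x^1)+\dots+f(x^t)=b\text{ in }\mathbb F\big].$$
This is a Boolean function of $nt$ bits, and a query to it costs $t$ queries to $f$. Let $h_b$ be the random hypothesis obtained by running the expected-error learner of Theorem 4.4 on $F_b$, with distribution $\mu^t$, degree $(p-1)d$ and accuracy $\xi$. Define
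$$e(\mathbf x)=\min\Big\{1,\ \frac12\sum_{b\in\mathbb F}\Pr\big[h_b(\mathbf x)\ne F_b(\mathbf x)\big]\Big\},\qquad\kappa=\mathbb E_{\mathbf x\sim\mu^t}\,e(\mathbf x).$$
The probability in the definition of $e$ is over the learner alone.

**Lemma 5.1.** $\kappa\le t\cdot\mathrm{opt}_d(f)+\tau^3/8$.

*Proof.* Let $P$ attain $\mathrm{opt}_d(f)$. The polynomial
$$Q_b(\mathbf x)=1-\big(P(x^1)+\dots+P(x^t)-b\big)^{p-1}$$
has degree at most $(p-1)d$ and is the indicator of $\sum_iP(x^i)=b$. At any $\mathbf x$, at most two of the $Q_b$ differ from the corresponding $F_b$. None differs if $P(x^i)=f(x^i)$ for all $i$. Hence $\sum_b\Pr[Q_b\ne F_b]\le2t\cdot\mathrm{opt}_d(f)$. Theorem 4.4 now gives $\kappa\le t\cdot\mathrm{opt}_d(f)+p\xi/2$. ∎

### 5.2 Decoding a Single Copy

Let $v_i(x)=\mathbb E[e(\mathbf x)\mid x^i=x]$. A single use of $h_b$ has error on the scale of $\kappa$, while we want error about $\kappa/t$. The next lemma shows that discarding a small amount $\tau$ from each $v_i$ saves the whole factor $t$.

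**Lemma 5.2.** *If $\kappa<\tau^2/2$, then $\sum_{i=1}^t\mathbb E_{x\sim\mu}(v_i(x)-\tau)_+\le\kappa$.*

*Proof.* Denote the sum by $A$. Let $B_i=\{x:v_i(x)>\tau\}$ and $\lambda=\sum_i\mu(B_i)$. Fix $\theta\in[0,1]$. Mark each index independently with probability $\theta$, and let $J$ be the number of marked indices $i$ with $x^i\in B_i$. Then
$$\mathbb E[eJ]=\theta\sum_i\mathbb E[v_i\mathbf 1_{B_i}]=\theta(A+\tau\lambda).$$
Since $0\le e\le1$, we have $eJ\le e+\binom J2$ pointwise. Also, $J$ is a sum of independent indicators with total mean $\theta\lambda$, so $\mathbb E\binom J2\le(\theta\lambda)^2/2$. Therefore
$$0\le\theta A\le\kappa+\frac{(\theta\lambda)^2}2-\tau\theta\lambda. \tag{2}$$
If $\lambda\ge\tau$, the choice $\theta=\tau/\lambda$ makes the right side $\kappa-\tau^2/2<0$, which is impossible. So $\lambda<\tau$, and (2) with $\theta=1$ gives $A\le\kappa$. ∎

> **Algorithm 5.1: SumLearn$_t$**
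>
> **Input:** queries to $f$; samples from $\mu$; parameters $d,\gamma,\varepsilon$.
>
> 1. Draw $i$ uniformly from $[t]$ and a threshold $T$ uniformly from $[2\tau,1-2\tau]$.
> 2. Construct $R=\lceil\ln(1/\varepsilon)/(2\tau^2)\rceil$ independent *votes*, each as follows. Draw $x^j\sim\mu$ for all $j\ne i$, and use queries to compute $b=\sum_{j\ne i}f(x^j)\in\mathbb F$. Learn fresh hypotheses $h_b$ and $h_{b+1}$. The vote is the function
> $$W(x)=\tfrac12\big(h_{b+1}(\mathbf x)+1-h_b(\mathbf x)\big),$$
> where $\mathbf x$ has $x$ in position $i$ and the stored points elsewhere.
> 3. **Output** the circuit $h(x)=\mathbf 1[\overline W(x)>T]$, where $\overline W$ is the average of the votes.

**Lemma 5.3.** *If $\kappa<\tau^2/2$, then SumLearn$_t$ has expected error at most $\dfrac{\kappa}{(1-4\tau)t}+\varepsilon$.*

*Proof.* Fix $i$ and $x$. In each vote, $F_{b+1}(\mathbf x)=f(x)$ and $F_b(\mathbf x)=1-f(x)$. Consequently
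$$|W(x)-f(x)|=\tfrac12\big(\mathbf 1[h_{b+1}(\mathbf x)\ne F_{b+1}(\mathbf x)]+\mathbf 1[h_b(\mathbf x)\ne F_b(\mathbf x)]\big).$$
Given $\mathbf x$, this has expectation at most $e(\mathbf x)$. Averaging over the stored points, its expectation is at most $v_i(x)$.

The votes are independent and take values in $[0,1]$. By Hoeffding's inequality,
$$|\overline W(x)-f(x)|\le v_i(x)+\tau,$$
except with probability $e^{-2R\tau^2}\le\varepsilon$. Given the votes, the probability over $T$ that $h(x)\ne f(x)$ is at most $(|\overline W(x)-f(x)|-2\tau)_+/(1-4\tau)$. Thus
$$\Pr[h(x)\ne f(x)\mid i,x]\le\frac{(v_i(x)-\tau)_+}{1-4\tau}+\varepsilon .$$
Average over $i$ and $x$, and apply Lemma 5.2. ∎

### 5.3 Putting It Together

**Theorem 5.4.** *There is an algorithm that, for every $f$ and every product distribution, outputs with probability at least $9/10$ a circuit of error at most $(1+\gamma)\,\mathrm{opt}_d(f)+\varepsilon$. Its running time is $\exp(O(d^2\gamma^{-6}\log^2(n/\varepsilon)))$.*

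*Proof.* Consider the learner of Theorem 4.4 applied to $f$ with accuracy $\xi$, together with SumLearn$_t$ for every power of two $1\le t\le1/\varepsilon$. Each call to Theorem 4.4 involves at most $n/\varepsilon$ variables, degree $O(d)$ and accuracy $\Theta(\gamma^3)$. So all these learners run within the stated time.

Let $\rho=\max\{\mathrm{opt}_d(f),\varepsilon\}$. We show that one of the learners has expected error at most $(1+\gamma)\rho+\varepsilon$.

If $\rho>\tau^2/4$, then $\xi\le\tau\rho$, and the first learner has expected error at most $(1+\tau)\rho$.

Otherwise there is a power of two $t$ with $\tau^2/8<t\rho\le\tau^2/4$, and it satisfies $1\le t\le1/\varepsilon$. For this $t$, Lemma 5.1 gives
$$\kappa\le t\rho+\tau^3/8\le(1+\tau)t\rho<\tau^2/2 .$$
By Lemma 5.3 and $\tau=\gamma/10$, the expected error of SumLearn$_t$ is at most
$$\frac{1+\tau}{1-4\tau}\,\rho+\varepsilon\le(1+\gamma)\rho+\varepsilon .$$

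Lemma 2.1 now finds a hypothesis of error at most $(1+\gamma)\rho+2\varepsilon\le(1+\gamma)\,\mathrm{opt}_d(f)+4\varepsilon$. Replacing $\varepsilon$ by $\varepsilon/4$ completes the proof. ∎

*Proof of Theorem 1.2.* By Lemma 2.2, choose $d=O(\log^\Delta(s/\varepsilon))$ with $\mathrm{opt}_d(f)\le\mathrm{opt}+\varepsilon/4$. Apply Theorem 5.4 with accuracy $\varepsilon/2$. ∎

## 6 Conclusion

The rank argument behind the lower bounds for $\mathsf{AC}^0[p]$ can be read as a relaxation of a decoding problem. Its mean width then bounds the excess error of a learner. Theorem 3.4 applies to any relaxation of the Reed–Muller code, so a narrower one would immediately give a faster algorithm.

We do not know whether error $\mathrm{opt}+\varepsilon$ can be achieved in time quasi-polynomial in both $n$ and $1/\varepsilon$. Such a learner could be run on an explicit truth table to test that a random function has correlation $n^{-\omega(1)}$ with every polynomial of polylogarithmic degree. The rank bound used here stops at about $d/\sqrt n$. It would also be interesting to reduce the exponent of $1/\gamma$ in Theorem 1.2, and to find a learner whose hypothesis is itself a polynomial of low degree.
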